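# A percolation phase transition for the voter model in four dimensions, and a percolating phase in three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ráth and Valesin proved that the stationary measures of the nearest-neighbour voter model on $\mathbb Z^d$ have a non-trivial percolation threshold $\alpha_c$ for $d\ge5$. They left dimensions 3 and 4 open. We prove that $0<\alpha_c<1$ for $d=4$ and that $\alpha_c<1$ for $d=3$. For every $d\ge 4$ we also prove exponential decay of connection probabilities at low density. The results hold for every symmetric irreducible finite-range voting kernel, and uniformly in the noise rate for the noisy voter model.

## 1. Introduction

### 1.1 The problem and previous results

Let $d\ge3$. Let $q$ be a symmetric probability measure on $\mathbb Z^d\setminus\{0\}$ whose support is finite and generates $\mathbb Z^d$. In the voter model each site has a colour, 0 or 1, and site $x$ copies the colour of $y$ at rate $q(y-x)$. The extremal stationary measures form a family $\mu_\alpha$, indexed by the density $\alpha\in[0,1]$ of 1's [Li, Ch. V]. Call sites of colour 1 *open*, and put

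$$\alpha_c=\sup\{\alpha:\ \mu_\alpha(\text{there is an infinite open nearest-neighbour cluster})=0\}.$$

Is $0<\alpha_c<1$? The question goes back to Lebowitz and Saleur [LS] and to Bricmont, Lebowitz and Maes [BLM]; see [ML] for simulations. Neither inequality is obvious, because correlations decay only like $|x|^{2-d}$. The best previous results are the following.

* Ráth and Valesin [RV1] proved $0<\alpha_c<1$ for $d\ge5$. For $d=3,4$ they proved it when $q$ is uniform on a sufficiently large ball. Their bounds on connection probabilities are stretched exponential.
* The same authors [RV2] showed that $\alpha_c$ tends to the Bernoulli threshold as the range tends to infinity.
* Astoquillca, Severo, Szabó and Valesin [ASSV] proved the analogous limit for the voter model with fast stirring.

In dimensions 3 and 4, all these results need a large parameter that weakens the correlations. For the nearest-neighbour model in these dimensions, to my knowledge, neither $\alpha_c>0$ nor $\alpha_c<1$ was known.

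### 1.2 The marked genealogy and the results

We use the lattice form of the marked backward web of Fontes, Isopi, Newman and Ravishankar [FINR]. For each ordered pair $(u,v)$, place arrows from $u$ to $v$ at the times of an independent Poisson process of rate $q(v-u)$. Let $(X^x_t)_{t\ge0}$ be the right-continuous path that starts at $x$ and follows the arrows. These paths are coalescing random walks. The parameter $t$ measures time into the past, and we call it *depth*. Write $x\sim y$ if $X^x$ and $X^y$ ever coalesce.

Fix a set of *marks* $\mathcal M\subset\mathbb Z^d\times[0,\infty)$, with finitely many marks in each bounded set. Give every mark, and every equivalence class of $\sim$, an independent Bernoulli($\alpha$) colour. Let $\xi(x)$ be the colour of the first mark on the path $t\mapsto(X^x_t,t)$. If there is no such mark, let $\xi(x)$ be the colour of the class of $x$. By duality:

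* $\mathcal M=\emptyset$ gives $\mu_\alpha$.
* Poisson marks of rate $\lambda>0$, independent of the arrows, give the stationary noisy voter model with noise rate $\lambda$ [GM].
* $\mathcal M=\mathbb Z^d\times\{t\}$ gives the voter model at time $t$, started from product measure.

Let $|\cdot|$ be the supremum norm and $B(x,r)$ its closed ball. Fix an integer $\rho\ge1$ and set

$$V=\mathbb Z^d\quad(d\ge4),\qquad V=\mathbb Z^2\times\{-\rho,\dots,\rho\}\quad(d=3).$$

A *$\rho$-path* is a finite sequence of sites of $V$ in which consecutive sites are at distance at most $\rho$.

**Theorem 1.** There are $\alpha_0,c,C>0$, depending only on $d,q,\rho$, such that for all $\alpha\le\alpha_0$, all $\mathcal M$, all $x\in V$ and all $N\ge2$,

$$\mathbb P\big(\text{an open $\rho$-path from $x$ reaches distance at least }N\big)\le
\begin{cases}Ce^{-cN},&d\ge4,\\ Ce^{-cN/(\log N)^3},&d=3.\end{cases}$$

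**Corollary 2.** For every $q$, and in particular for the nearest-neighbour voter model:

1. $0<\alpha_c<1$ if $d\ge4$.
2. $\alpha_c<1$ if $d=3$.

In both cases, for $\alpha$ close to 1 there is almost surely an infinite open cluster inside a coordinate plane.

Part 1 settles the case $d=4$ left open in [RV1]. The exponential bound also improves on [RV1] for $d\ge5$. It has the right order, since any $N+1$ given sites are all open with probability at least $\alpha^{N+1}$.

In dimension 3 we prove one of the two conjectured inequalities. Theorem 1 excludes low-density percolation in every fixed slab, but **we do not prove $\alpha_c>0$ on all of $\mathbb Z^3$**. Ráth and Valesin relate voter percolation heuristically to total disconnectedness of the support of super-Brownian motion. In $\mathbb R^3$ that is a long-standing problem of Dawson; see [PS].

### 1.3 Method and credit

The construction in [FINR] reads colours from marks on the backward genealogy. It controls that genealogy by *age truncation*: once the youngest pieces of the paths are discarded, a dense web becomes sparse. Our contraction step resembles this, but concerns adjacency between lineages. We replace each site by its ancestor at a fixed depth $S$, and retain the graph that records which ancestors have adjacent descendants. The proof has two main steps.

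* **Section 3.** For large $S$, the part of $V$ in a box of side $L$ contracts to a graph with at most $\varepsilon L^{2d-4}$ edges on average.
* **Section 4.** At low density, *any* graph with $m$ edges in such a box has an open crossing with probability at most $CmL^{4-2d}$. This bound is multiplicative over sparse families of boxes.

Without contraction, these bounds give a small probability only for $d\ge5$. Four-dimensional space and slabs in three dimensions are exactly the borderline cases, and contraction supplies the missing small factor.

The overall strategy, a union bound over a few lineages in each of many separated boxes, is that of [RV1]. The binary-tree renormalisation comes from [Sz, Ra], and we use nearly dyadic scales as in [GRS]. The forest expansion in Section 4 is in the spirit of tree-graph inequalities [AN]. It is summed by an induction familiar from cluster expansions [KP].

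Unless stated otherwise, constants $c,C$ depend only on $d,q,\rho$ and may change from line to line. We write $\mathsf e(G)$ for the number of edges of a simple graph $G$.

## 2. Random walk estimates

All walks have step law $q$. We write $W^u$ for a rate-one walk started at $u$. Walks with different superscripts are independent.

Let $\mathrm{Vis}_n(w)$ be the event that a walk visits $w$ during $[n,n+1]$, where $n\ge0$ is an integer. The following standard bounds hold uniformly over walks $W$ with a deterministic, time-dependent jump rate in $[1,3]$:

$$\mathbb P\Big(\max_{r\le s}|W_r-W_0|\ge a\Big)\le Ce^{-ca/\sqrt{1+s}},\tag{2.1}$$

$$\mathbb P(\mathrm{Vis}_n(w))\le C(1+n)^{-d/2}e^{-c_0|w-W_0|/\sqrt{1+n}}.\tag{2.2}$$

For (2.1), apply Doob's inequality to the exponential martingales of the coordinates, with parameter $\pm(1+s)^{-1/2}$. Next, split the time interval in half and combine (2.1) with the local limit bound $\sup_w\mathbb P(W_s=w)\le C(1+s)^{-d/2}$. This bounds $\mathbb P(W_{n+1}=w)$ by the right side of (2.2). Finally, a walk that visits $w$ during $[n,n+1]$ stays there until time $n+1$ with probability at least $e^{-3}$, which gives (2.2).

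Put $g(u)=(1+|u|)^{2-d}$, and let $M_{uv}$ be the event that $W^u_s=W^v_s$ for some $s$. Green function estimates and transience [LL, Ch. 4] give

$$cg(u-v)\le\mathbb P(M_{uv})\le Cg(u-v).\tag{2.3}$$

For a path $\gamma$, let $J_n(\gamma)$ be its number of jumps in $(n,n+1]$. During $[n,n+1]$ the path occupies at most $1+J_n(\gamma)$ sites.

**Lemma 3.**

(a) For all $a,b\in\mathbb Z^d$,
$$\mathbb P(0\sim a\sim b)\le C\big[g(a)g(b)+g(a)g(a-b)+g(b)g(a-b)\big].$$

(b) For each $\eta\in(0,1)$ there is $c_\eta>0$ such that the following holds for all large $r$. If $u,u',v,v'$ have all pairwise distances in $[\eta r,r/\eta]$, then
$$\mathbb P(u\sim u',\ v\sim v',\ u\not\sim v)\ge c_\eta r^{4-2d}.$$

*Proof.* For a deterministic path $\gamma$, let $\varphi_u(\gamma)=\mathbb P(W^u_s=\gamma_s\text{ for some }s)$. If $\gamma_0=0$, then (2.2) gives

$$\varphi_u(\gamma)\le C\sum_{n\ge0}\frac{1+J_n(\gamma)}{(1+n)^{d/2}}\Big(e^{-c|u|/\sqrt{1+n}}+\mathbf 1\big\{\max_{s\le n+1}|\gamma_s|\ge|u|/2\big\}\Big).$$

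Take $\gamma=W^0$, so that each $J_n$ is Poisson with mean 1. By Minkowski's inequality, Cauchy–Schwarz and (2.1), the $L^2$ norm of the right side is at most

$$C\sum_n(1+n)^{-d/2}e^{-c|u|/\sqrt{1+n}}\le Cg(u).$$

Hence

$$\|\varphi_u(W^v)\|_2\le Cg(u-v).\tag{2.4}$$

Build the coalescing walks from independent ones by letting one walk follow the other at each meeting.

(a) If two of the three points coincide, use (2.3). Otherwise, coalescence of all three requires one of the independent walks to meet both of the others. By (2.4),

$$\mathbb P(M_{0a}\cap M_{0b})=\mathbb E[\varphi_a(W^0)\varphi_b(W^0)]\le Cg(a)g(b).$$

The other two cases are symmetric.

(b) It suffices that $M_{uu'}\cap M_{vv'}$ occurs and that none of the other four pairs meets. By independence and (2.3), $\mathbb P(M_{uu'}\cap M_{vv'})\ge c(r/\eta)^{4-2d}$. By Cauchy–Schwarz, independence and (2.4),

$$\begin{aligned}\mathbb P(M_{uu'}\cap M_{vv'}\cap M_{uv})&=\mathbb E\big[\varphi_{u'}(W^u)\varphi_{v'}(W^v)\mathbf 1_{M_{uv}}\big]\\&\le Cg(u-u')\,g(v-v')\,g(u-v)^{1/2}.\end{aligned}$$

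For fixed $\eta$ this is $o(r^{4-2d})$. The other three pairs are treated in the same way. ∎

## 3. Contracting the lattice along the genealogy

Let $H=\mathbb Z^d$ if $d\ge4$, and $H=\mathbb Z^2\times\{0\}$ if $d=3$. Translations by $H$ preserve $V$. For $d\in\{3,4\}$ the lattice $H$ has dimension $2d-4$, and therefore

$$\sum_{a\in H,\ |a|\le R}g(a)^2\asymp\log R\qquad(R\ge2).\tag{3.1}$$

In these two dimensions, two classes that are adjacent once are adjacent infinitely often.

**Lemma 4.** Let $d\in\{3,4\}$ and $h\in\mathbb Z^d\setminus\{0\}$. Almost surely on $\{0\not\sim h\}$, there are infinitely many $a\in H$ with $a\sim0$ and $a+h\sim h$.

*Proof.* Put

$$E_a=\{0\not\sim h,\ a\sim0,\ a+h\sim h\},\qquad N_R=\sum_{a\in H,\ |a|\le R}\mathbf 1_{E_a}.$$

On $E_a\cap E_b$, each of the groups $\{0,a,b\}$ and $\{h,a+h,b+h\}$ coalesces completely, and the two groups never meet. Until they meet, the groups evolve as independent coalescing systems. Thus $\mathbb P(E_a\cap E_b)\le\mathbb P(0\sim a\sim b)^2$. Lemma 3(a) and (3.1) give

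$$\mathbb E N_R^2\le C(\log R)^2.\tag{3.2}$$

Suppose that $\Omega=\{0\not\sim h,\ \sup_RN_R<\infty\}$ has probability $\beta>0$. For $a\in H$ write $r=|a|$. Let $D_a$ be the event that, at depth $r^2$, the four paths from $0,h,a,a+h$ have all pairwise distances in $[\eta r,r/\eta]$. We claim that, if $\eta$ is small enough in terms of $\beta$,

$$\mathbb P(\Omega\cap D_a)\ge\beta^2/2\quad\text{for all large }|a|.\tag{3.3}$$

This follows from three observations.

* The arrow processes out of different sites are i.i.d., hence mixing under translations. So $\mathbb P(\Omega\cap\{a\not\sim a+h\})\to\beta\,\mathbb P(0\not\sim h)\ge\beta^2$.
* By (2.3), the probability that one of $0,h$ coalesces with one of $a,a+h$ tends to 0.
* Each pair of paths moves independently until it meets. By (2.1) and (2.2), for large $r$ the probability that a given pair has not met by depth $r^2$, and is then at a distance outside $[\eta r,r/\eta]$, is at most $C\eta^d+Ce^{-c/\eta}$.

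Fix such an $\eta$, and let $0<\delta\le\beta^2/4$. Choose an event $\Omega'$, determined by the arrows up to some finite depth, with $\mathbb P(\Omega\triangle\Omega')\le\delta$. For large $|a|$, the event $\Omega'\cap D_a$ is determined by the arrows up to depth $r^2$ and has probability at least $\beta^2/4$. The Markov property at that depth and Lemma 3(b) give

$$\mathbb P(\Omega'\cap E_a)\ge\tfrac14\beta^2c_\eta|a|^{4-2d}.$$

Summing over $a$, we get

$$\liminf_{R\to\infty}\frac{\mathbb E[N_R;\Omega']}{\log R}\ge c'>0,$$

where $c'$ does not depend on $\delta$ or $\Omega'$.

On the other hand, (3.2) and Cauchy–Schwarz give

$$\frac{\mathbb E[N_R;\Omega']}{\log R}\le\frac{\mathbb E[N_R;\Omega]}{\log R}+C\sqrt\delta.$$

The first term on the right tends to 0, because $N_R/\log R$ is bounded in $L^2$ and tends to 0 on $\Omega$. So $c'\le C\sqrt\delta$, which is false for small $\delta$. ∎

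For integers $S,L\ge1$, let $\Lambda_L=V\cap B(0,3L)$. Let $\Gamma_{S,L}$ be the simple graph with vertices $X^x_S$, $x\in\Lambda_L$, and edges

$$\{X^x_S,X^y_S\},\qquad x,y\in\Lambda_L,\quad|x-y|\le\rho,\quad X^x_S\ne X^y_S.$$

Each edge is counted once, however many pairs $x,y$ produce it.

**Proposition 5.** For every $d\ge3$ and $\varepsilon>0$ there is $S$ such that $\mathbb E\,\mathsf e(\Gamma_{S,L})\le\varepsilon L^{2d-4}$ for all large $L$.

*Proof.* For $d\ge5$ this follows from $\mathsf e(\Gamma_{S,L})\le CL^d$. Let $d\in\{3,4\}$, so that $\Lambda_L$ has at most $CL^{2d-4}$ sites. Fix $h$ with $0<|h|\le\rho$, and define

$$\pi(x)=(X^x_S,X^{x+h}_S),\qquad \nu_S(x)=\#\{a\in(x+H)\cap B(x,S):\pi(a)=\pi(x)\}\ge1,$$

$$\varepsilon_S(h)=\mathbb E\Big[\frac{\mathbf 1\{X^0_S\ne X^h_S\}}{\nu_S(0)}\Big].$$

On $\{0\sim h\}$ the numerator vanishes for large $S$. On $\{0\not\sim h\}$ the denominator tends to infinity, by Lemma 4. So $\varepsilon_S(h)\to0$ by dominated convergence.

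Partition $\Lambda_L$ into groups according to the value of $\pi$. Every edge produced by a pair $(x,x+h)$ corresponds to a group whose value has two different entries. At most $CSL^{2d-5}$ groups contain a site $x$ with $(x+H)\cap B(x,S)\not\subset\Lambda_L$. In any other group, $\nu_S(x)$ is at most the size of the group for each of its sites $x$, so the sum of $1/\nu_S(x)$ over the group is at least 1. Taking expectations and summing over $h$ gives

$$\mathbb E\,\mathsf e(\Gamma_{S,L})\le CL^{2d-4}\sum_{0<|h|\le\rho}\varepsilon_S(h)+CSL^{2d-5}.$$

Choose $S$ large, and then $L$ large. ∎

## 4. Graphs with few edges are rarely crossed

For finite $Z\subset\mathbb Z^d$, let $n_Z(r)$ be the largest number of points of $Z$ in a ball of radius $r$ with centre in $\mathbb R^d$. Call $Z$ *$A$-sparse* if its points are at mutual distance at least 11 and

$$\int_1^\infty n_Z(r)\,r^{1-d}\,dr\le A.$$

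Subsets of $A$-sparse sets are $A$-sparse. In this section constants may also depend on $A$.

**Proposition 6.** There is a constant $C_A$ with the following property. Let $L\ge2$ be a power of 2, let $\alpha\le L^{2-d}$, and let $Z$ be $A$-sparse. For each $z\in Z$, let $G_z$ be a deterministic simple graph with vertices in $\mathbb Z^d\cap B(Lz,4L)$. Call $G_z$ *crossed* if it contains a path of open vertices whose endpoints are at distance at least $L/2$. Then, for every $\mathcal M$,

$$\mathbb P(G_z\text{ is crossed for every }z\in Z)\le\prod_{z\in Z}C_A\,\mathsf e(G_z)\,L^{4-2d}.$$

*Proof.*

**Step 1: a crossing is witnessed by one edge.** Put $T=L^2$ and $\mathcal T=\{0,1,2,4,\dots,T\}$. For $t\in\mathcal T\setminus\{T\}$, let $t^+$ be the next element of $\mathcal T$, and set

$$a_t=\frac L{32}\Big(\frac{t^+}T\Big)^{1/4}.$$

Then $\sum_ta_t\le\frac L{32}(1-2^{-1/4})^{-1}<L/4$.

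A triple $(x,y,t)$, where $(x,y)$ is an oriented edge and $t\in\mathcal T$, is a *witness* if:

* $x$ and $y$ are open;
* $X^x_t\ne X^y_t$;
* either $t=T$ or $|X^x_{t^+}-X^x_t|>a_t$.

Every crossed graph has a witness. Indeed, let $v_0,\dots,v_m$ be an open path with $|v_0-v_m|\ge L/2$. If its vertices have not all coalesced by depth $T$, one of its edges gives a witness with $t=T$.

Otherwise $\Delta_t=X^{v_0}_t-X^{v_m}_t$ satisfies $|\Delta_0|\ge L/2$ and $\Delta_T=0$. Hence $|\Delta_{t^+}-\Delta_t|>2a_t$ for some $t\in\mathcal T\setminus\{T\}$. This forces $\Delta_t\ne0$. After reversing the path if necessary, it also gives $|X^{v_0}_{t^+}-X^{v_0}_t|>a_t$. Let $y$ be the first vertex of the path with $X^y_t\ne X^{v_0}_t$, and let $x$ be its predecessor. Then $(x,y,t)$ is a witness.

Now fix one triple $(x_z,y_z,t_z)$ for each $z\in Z$. Let $\mathcal W$ be the event that all of them are witnesses. Let $I=\{x_z,y_z:z\in Z\}$, and define

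$$\theta_{x_z}=\Big(\frac{1+t_z}T\Big)^{d/2},\quad\theta_{y_z}=1,\qquad\omega_{x_z}=\theta_{x_z}L^{2-d},\quad\omega_{y_z}=(1+t_z)^{1-d/2}.$$

Since $t_z\le T$,

$$\theta_i/\omega_i\le CL^{d-2}\qquad(i\in I).\tag{4.1}$$

We will prove

$$\mathbb P(\mathcal W)\le\prod_{i\in I}C\omega_i.\tag{4.2}$$

The proposition then follows by a union bound, because $\omega_{x_z}\omega_{y_z}=(1+t_z)L^{2-2d}$ and $\sum_{t\in\mathcal T}(1+t)\le CL^2$.

**Step 2: a forest of independent walks.** Call $B(Lz,5L)$ the *home* of both $x_z$ and $y_z$. Homes for different $z$ are disjoint. Run independent walks $W^i$, $i\in I$, all initially alive. When two living walks meet, kill one of them by the following rule.

* If at least one is away from its home, kill one that is away, breaking ties by a fixed order.
* Otherwise they are the walks from $x_z$ and $y_z$ for some $z$. Kill the one from $y_z$.

The survivor is the *parent* of the killed walk. From then on, the lineage of the killed walk follows the lineage of its parent. By the strong Markov property, the lineages have the law of $(X^i)_{i\in I}$. The parent relation defines a rooted forest on $I$ whose trees are the coalescence classes.

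Let $\mathcal A_{ij}$ be the set of pairs of paths $(\gamma,\gamma')$ for which there is a time $s$ with $\gamma_s=\gamma'_s$ and either

$$|\gamma_s-i|\ge L,\qquad\text{or}\qquad(i,j)=(y_z,x_z)\text{ for some $z$ and }s>t_z.$$

If $i=x_z$ and $t_z<T$, let

$$F_i=\Big\{\gamma:\max_{s\le t_z^+}|\gamma_s-i|\ge a_{t_z}/2\Big\}.$$

For all other $i$, let $F_i$ be the set of all paths.

Suppose the lineages satisfy the second and third witness conditions for every $z$. If $i$ has parent $p(i)$, the killing rule gives $(W^i,W^{p(i)})\in\mathcal A_{i,p(i)}$. Also $W^i\in F_i$ for every $i$. To check this for $i=x_z$ with $t_z<T$, note that if the walk is alive at time $t_z^+$, the third witness condition applies to the walk itself. If it has been killed by then, it was killed away from home and so has moved a distance at least $L$.

Paths in different classes are disjoint in space-time, so they receive their colours from different marks or classes. Given the arrows, all sites of $I$ are therefore open with probability at most $\alpha$ to the power of the number of classes meeting $I$. Consequently

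$$\mathbb P(\mathcal W)\le\sum_f\alpha^{\#\text{roots}(f)}\,\mathbb P\big(W^i\in F_i\ \forall i;\ (W^i,W^{p(i)})\in\mathcal A_{i,p(i)}\ \forall\text{ non-root }i\big),\tag{4.3}$$

where $f$ ranges over rooted forests on $I$ and $p$ is the parent map of $f$.

**Step 3: the total weight of the possible children of one path.** With $c_0$ from (2.2), define

$$K_n(u)=(T+n)^{-d/2}\exp\Big(-\frac{c_0|u|}{4\sqrt{T+n}}\Big),\qquad k(n)=L^{d-2}\sup_w\sum_{i\in I}K_n(w-i).$$

Put $r_n=\sqrt{T+n}/L\ge1$. A ball of radius $r_nL$ contains at most $2n_Z(r_n+4)\le Cn_Z(r_n)$ points of $I$. Tiling space with such balls gives $k(n)\le CL^{-2}r_n^{-d}n_Z(r_n)$. Compare the sum with an integral and substitute $n=L^2(r^2-1)$. This gives

$$\sum_{n\ge0}k(n)\le C\int_1^\infty n_Z(r)r^{1-d}\,dr\le C.$$

Set $m_{y_z}(n)=0$ and

$$m_{x_z}(n)=(1+t_z)^{d/2-1}(1+n)^{-d/2}\mathbf 1\{n\ge t_z\}.$$

Since $d\ge3$, we have $\sum_nm_j(n)\le C$. So there is a constant $C_1$ such that $\kappa_j(n)=(k(n)+m_j(n))/C_1$ satisfies $\sum_n\kappa_j(n)\le1$ for all $j\in I$. Define

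$$U_j(\gamma)=\sum_{n\ge0}\kappa_j(n)\,(1+J_n(\gamma)).$$

We claim that

$$\mathbb E\big[e^{U_i(W^i)};\,W^i\in F_i\big]\le C\theta_i,\tag{4.4}$$

$$\mathbb E\big[e^{U_i(W^i)};\,W^i\in F_i\cap\mathrm{Vis}_n(w)\big]\le C\theta_iK_n(w-i)\qquad\text{if }|w-i|\ge L,\tag{4.5}$$

$$\mathbb E\big[e^{U_i(W^i)};\,W^i\in\mathrm{Vis}_n(w)\big]\le C(1+n)^{-d/2}\qquad\text{for all }w.\tag{4.6}$$

The $J_n(W^i)$ are independent Poisson variables of mean 1, so

$$\mathbb E\, e^{U_i(W^i)}=\exp\sum_n\big(\kappa_i(n)+e^{\kappa_i(n)}-1\big)\le e^3.$$

Let $\mathbb Q$ be the law of $W^i$ weighted by $e^{U_i}$ and normalised. Under $\mathbb Q$ the walk has jump rate $e^{\kappa_i(n)}\in[1,3]$ on $(n,n+1]$. Thus (2.1) and (2.2) apply to $\mathbb Q$, and it suffices to bound the three events under $\mathbb Q$.

Bound (4.6) is immediate. When $F_i$ is the set of all paths, $\theta_i\ge1$ and (4.4) is trivial. Otherwise $i=x_z$ with $t=t_z<T$, and (2.1) gives

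$$\mathbb Q(F_i)\le C\exp\big(-c(T/t^+)^{1/4}\big)\le C\theta_i^2.$$

This proves (4.4).

For (4.5), put $b=|w-i|/\sqrt{1+n}\ge L/\sqrt{1+n}$. We first show that

$$\mathbb Q(F_i\cap\mathrm{Vis}_n(w))\le C\theta_i(1+n)^{-d/2}e^{-c_0b/2}.\tag{4.7}$$

If $\theta_i\ge1$, this follows from (2.2). Otherwise $i=x_z$ with $t=t_z<T$, and there are two cases.

* If $n\le2t^+$, then $e^{-c_0b/2}\le e^{-c\sqrt{T/t^+}}\le C\theta_i$, so (2.2) again suffices.
* If $n>2t^+$, the Markov property at $t^+$ bounds the left side by $C\,\mathbb Q(F_i)(1+n)^{-d/2}\le C\theta_i^2(1+n)^{-d/2}$. Take the geometric mean of this bound and (2.2).

This proves (4.7). Since $(T+n)/(1+n)\le1+b^2$, we have $(1+n)^{-d/2}e^{-c_0b/4}\le C(T+n)^{-d/2}$. So (4.7) implies (4.5).

Now fix $j\in I$ and a deterministic path $\gamma$. Take a union bound over $n$ and over the at most $1+J_n(\gamma)$ sites that $\gamma$ occupies during $[n,n+1]$. Use (4.5) and (4.1) for the first alternative in the definition of $\mathcal A_{ij}$, and (4.6) for the second. We obtain

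$$\begin{aligned}\sum_{i\ne j}\frac1{\omega_i}\,\mathbb E\big[e^{U_i(W^i)};\,W^i\in F_i,\ (W^i,\gamma)\in\mathcal A_{ij}\big]&\le C\sum_n(1+J_n(\gamma))\big(k(n)+m_j(n)\big)\\&\le C_2\,U_j(\gamma),\end{aligned}\tag{4.8}$$

where $C_2$ is a constant that we now fix.

**Step 4: summing over forests.** Let $\tau$ be a tree on a subset of $I$, rooted at $j$, with parent map $p$. Define

$$w(\tau,\gamma)=\mathbb P\big(W^i\in F_i\text{ and }(W^i,W^{p(i)})\in\mathcal A_{i,p(i)}\ \ \forall i\in\tau\setminus\{j\}\big)\prod_{i\in\tau\setminus\{j\}}\frac1{C_2\omega_i},$$

where $W^j$ is replaced by the deterministic path $\gamma$. We claim that

$$\sum_{\tau\text{ rooted at }j}w(\tau,\gamma)\le e^{U_j(\gamma)}.\tag{4.9}$$

We prove this for the sum over trees of height at most $\ell$, by induction on $\ell$, simultaneously for all $j$ and $\gamma$. For $\ell=0$ the sum is 1.

A tree of height at most $\ell+1$ is specified by the children of $j$ and, for each child, a subtree of height at most $\ell$. These subtrees involve disjoint sets of independent walks, so the weight factorises. After factorising, drop the requirement that the subtrees be disjoint and apply the induction hypothesis. The sum is then at most

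$$\prod_{i\ne j}\Big(1+\frac1{C_2\omega_i}\mathbb E\big[e^{U_i(W^i)};\,W^i\in F_i,\ (W^i,\gamma)\in\mathcal A_{ij}\big]\Big).$$

By (4.8) this is at most $e^{U_j(\gamma)}$, which proves (4.9).

Each term of (4.3) factorises over the trees of the forest. Drop disjointness once more and use (4.9):

$$\mathbb P(\mathcal W)\le\prod_{i\in I}(C_2\omega_i)\ \prod_{j\in I}\Big(1+\frac\alpha{C_2\omega_j}\mathbb E\big[e^{U_j(W^j)};\,W^j\in F_j\big]\Big).$$

By (4.4), (4.1) and $\alpha\le L^{2-d}$, each factor of the second product is at most $C$. This proves (4.2). ∎

## 5. Proofs of the main results

### 5.1 Bad cells

Let $L>2\rho$ be a power of 2. The *cells*

$$Q_z=V\cap\big(Lz+[-L/2,L/2)^d\big),\qquad z\in H,$$

partition $V$. Call $z$ *bad* if some open $\rho$-path starts in $Q_z$ and reaches distance at least $L$ from its starting point. If we stop the path when it first does so, it lies in $Lz+\Lambda_L$.

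**Proposition 7.** For all $A,\delta>0$ there are $L$ and $\alpha_0>0$ such that, for all $\alpha\le\alpha_0$, all $\mathcal M$ and all $A$-sparse $Z\subset H$,

$$\mathbb P(\text{every }z\in Z\text{ is bad})\le\delta^{\#Z}.$$

*Proof.* Fix a depth $S$. Let $\mathcal F_S$ be generated by the arrows and the mark colours at depths at most $S$. Let $\xi'$ be the field defined like $\xi$, but from the paths started at depth $S$, using only the arrows and marks at greater depth.

Two sites $x,y$ are in the same class exactly when the paths started at depth $S$ from $X^x_S$ and $X^y_S$ coalesce. So we may generate the class colours for $\xi$ from those for $\xi'$. The field $\xi'$ is then independent of $\mathcal F_S$, and $\xi(x)=\xi'(X^x_S)$ whenever $X^x$ meets no mark by depth $S$.

Call $z$ *wild* if, for some $x\in Lz+\Lambda_L$, one of the following happens by depth $S$:

* $X^x$ moves more than $L/4$ away from $x$;
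* $X^x$ meets a mark, and the first mark it meets has colour 1.

Otherwise call $z$ *tame*. Let $G_z$ be defined like $\Gamma_{S,L}$, with $Lz+\Lambda_L$ in place of $\Lambda_L$. It is $\mathcal F_S$-measurable. If $z$ is tame, its vertices lie in $B(Lz,4L)$.

Suppose $z$ is tame and bad, and take an open $\rho$-path in $Lz+\Lambda_L$ whose endpoints are at distance at least $L$. No lineage of this path meets a mark by depth $S$, since the first such mark would have colour 0. So $x\mapsto X^x_S$ sends the path to a $\xi'$-open sequence of vertices of $G_z$, in which consecutive vertices are equal or adjacent. The endpoints of this sequence are at distance at least $L/2$. Hence $G_z$ is crossed in $\xi'$.

Condition on $\mathcal F_S$, and apply Proposition 6 to $\xi'$ and the tame points of $Z$. For $\alpha\le L^{2-d}$,

$$\mathbb P(\text{every }z\in Z\text{ is bad}\mid\mathcal F_S)\le\prod_{z\in Z}Y_z,\qquad Y_z=\mathbf 1_{\{z\text{ wild}\}}+\mathbf 1_{\{z\text{ tame}\}}\,C_A\,\mathsf e(G_z)L^{4-2d}.$$

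To evaluate $Y_z$, it suffices to follow each path until depth $S$ or until it has moved more than $L/4$. So $Y_z$ depends only on the arrows out of, and the mark colours at, sites of $B(Lz,4L)$. These boxes are disjoint, so the $Y_z$ are independent. By (2.1),

$$\mathbb EY_z\le CL^d\big(e^{-cL/\sqrt{1+S}}+\alpha\big)+C_AL^{4-2d}\,\mathbb E\,\mathsf e(\Gamma_{S,L}).$$

By Proposition 5, choose $S$ so that the last term is at most $\delta/2$ for all large $L$. Then choose $L$ large, and finally $\alpha_0\le L^{2-d}$ small, so that $\mathbb EY_z\le\delta$. None of these choices depends on $\mathcal M$ or $Z$. ∎

### 5.2 Sparse subsets of a path

A *$*$-path* is a sequence in $H$ whose consecutive points are at distance at most 1. For $j\ge1$ put

$$D_j=\lceil11(3/2)^j\rceil\quad(d\ge4),\qquad D_j=11j^22^j\quad(d=3).$$

In both cases $D_j$ is increasing and $\sum_j2^jD_j^{2-d}<\infty$. Define $R_0=0$ and $R_j=2R_{j-1}+D_j$. Then $R_n=\sum_{j\le n}2^{n-j}D_j$, so

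$$R_n\le C2^n\quad(d\ge4),\qquad R_n\le Cn^32^n\quad(d=3).\tag{5.1}$$

**Lemma 8.** There are constants $A,K$ and families $\mathcal Z_n$ of subsets of $H$, $n\ge0$, such that:

1. $\#\mathcal Z_n\le K^{2^n}$.
2. Each $Z\in\mathcal Z_n$ is $A$-sparse and has $2^n$ points.
3. Every $*$-path from 0 that reaches distance $R_n$ contains some $Z\in\mathcal Z_n$.

*Proof.* A *$j$-segment* is a $*$-path from some $z$ to some $z'$ that lies in $B(z,R_j)$ and has $|z-z'|=R_j$. Every $*$-path that reaches distance $R_j$ from its start has an initial $j$-segment.

For $j\ge1$, a $j$-segment contains two $(j-1)$-segments. One is obtained by following it forwards from $z$, and the other by following it backwards from $z'$, in each case until distance $R_{j-1}$ is first reached. They are at distance at least $R_j-2R_{j-1}=D_j$ from each other. Iterating, starting from an $n$-segment, produces $2^n$ points of that segment. Let $\mathcal Z_n$ be the family of all sets obtained in this way from $n$-segments starting at 0. Property 3 holds by construction.

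A set in $\mathcal Z_j$ is determined by the endpoint $z'$ and two members of $\mathcal Z_{j-1}$. So $\#\mathcal Z_j\le(2R_j+1)^d(\#\mathcal Z_{j-1})^2$, and

$$2^{-n}\log\#\mathcal Z_n\le d\sum_{j\ge1}2^{-j}\log(2R_j+1)<\infty.$$

This gives property 1.

Points of $Z\in\mathcal Z_n$ are at mutual distance at least $D_1\ge11$. For $j<n$, points in different $j$-segments of the construction are at distance at least $D_{j+1}$. Hence $n_Z(r)\le2^j$ whenever $r<D_{j+1}/2$; for $j\ge n$ this bound is trivial. Therefore

$$\int_1^\infty n_Z(r)r^{1-d}\,dr\le1+C\sum_{j\ge1}2^jD_j^{2-d}=:A.$$

This gives property 2. ∎

### 5.3 Proof of Theorem 1

Take $A,K$ from Lemma 8. Take $L,\alpha_0$ from Proposition 7 with $\delta=1/(eK)$. A translation by an element of $H$ only changes $\mathcal M$, so we may assume $x\in Q_0$.

Let $N\ge L(R_n+2)$, and suppose an open $\rho$-path joins $x$ to a point at distance at least $N$. Every site of this path is at distance at least $N/2\ge L$ from one of its two endpoints. So every cell that the path visits is bad. The indices of these cells form a $*$-path from 0 that reaches distance at least $N/L-1\ge R_n$.

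By Lemma 8, some $Z\in\mathcal Z_n$ then consists entirely of bad points. By Proposition 7, this has probability at most

$$K^{2^n}\delta^{2^n}=e^{-2^n}.$$

Take the largest $n$ with $L(R_n+2)\le N$. By (5.1), $2^n\ge cN$ if $d\ge4$, and $2^n\ge cN/(\log N)^3$ if $d=3$. Values $N<2L$ are absorbed into the constant $C$. ∎

### 5.4 Proof of Corollary 2

Take $\rho=1$ and $\mathcal M=\emptyset$. If $d\ge4$ and $\alpha\le\alpha_0$, Theorem 1 shows that all open clusters are almost surely finite. So $\alpha_c\ge\alpha_0$.

Now let $d\ge3$ and $\alpha\ge1-\alpha_0$. The field $1-\xi$ has law $\mu_{1-\alpha}$, so Theorem 1 applies to the closed sites. Work in the plane $\mathbb Z^2\times\{0\}^{d-2}\subset V$.

A closed $*$-circuit in this plane that surrounds $[-m,m]^2$ passes through $(n,0,\dots,0)$ for some $n>m$, and reaches distance at least $n$ from that point. The bounds in Theorem 1 are summable in $n$. By Borel–Cantelli, almost surely some square $[-m,m]^2$ is surrounded by no closed $*$-circuit. By planar duality for site percolation, the plane then contains an infinite open nearest-neighbour path. Hence $\alpha_c\le1-\alpha_0$. ∎

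The same argument applies to every $\mathcal M$, with the same $\alpha_0$. Both conclusions therefore hold uniformly in the noise rate for the stationary noisy voter model, and at every fixed time for the voter model started from product measure.
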